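\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{tikz-cd}
\usepackage[hidelinks]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newtheorem{defi}[theo]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\TT}{\mathbb{T}}
\DeclareMathOperator{\Nm}{Nm}

\title{Polynomial factorization of holomorphic maps into rational varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the solution of the Gromov--Vaserstein problem from matrix groups to all smooth complete rational varieties. For such a variety $Y$ and every $d$ there is a single morphism $P:\CC^N\to Y$ through which every null-homotopic holomorphic map from a $d$-dimensional Stein space to $Y$ factors holomorphically. In particular, all entire curves in $Y$ arise by substituting entire functions into one polynomial map. The theorem holds more generally for every smooth variety that receives a morphism from an affine space with Zariski local sections. When such a variety is affine, we prove that any two homotopic holomorphic maps are joined by one algebraic spray, which depends only on the variety and on $d$.
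\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A complex matrix of determinant one is a product of a bounded number of elementary matrices. Gromov \cite[3.5.G]{Gro} asked whether such a factorization can be made to depend holomorphically on parameters. He named the question after Vaserstein, who had settled it for continuous parameters \cite{Vas}. The answer is due to Ivarsson and Kutzschebauch.

\begin{theo}[\cite{IK}]\label{old-theo}
Given $n$ and $d$, there is a number $K$ such that each null-homotopic holomorphic map from a reduced Stein space of dimension $d$ to $\mathrm{SL}_n(\CC)$ is a product of $K$ holomorphic unitriangular matrices, alternately lower and upper.
\end{theo}

The symplectic version was proved by Ivarsson, Kutzschebauch and L\o w \cite{IKL} and by Schott \cite{Scho}. Huang, Kutzschebauch and Tran \cite{HKT} found a simpler proof, together with estimates for the number of factors. Automorphisms of rank two bundles are treated in \cite{IoK}, and continuous orthogonal matrices in \cite{HT}.

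Multiplying $K$ unitriangular matrices is a polynomial map $\CC^N\to\mathrm{SL}_n(\CC)$, and Theorem \ref{old-theo} says that all null-homotopic holomorphic maps lift along it. In this form the statement makes sense without a group. Gromov's motivation was of this more general kind: to know when homotopic holomorphic maps are \emph{$s$-homotopic}, that is, related by an iterated spray (see the account in \cite{Kut}). To our knowledge, the results on this question so far concern linear groups and their bundles, and rest on matrix identities. For algebraically elliptic targets one has surjective morphisms from affine spaces \cite{Kus}, which is the case $d=0$.

In this paper we prove the factorization theorem for a class of targets that need not carry any group action. Varieties are complex algebraic varieties, and morphisms are regular maps.

\begin{defi}
Let $Y$ be a smooth irreducible variety. A \textbf{chart} of $Y$ is a nonempty Zariski open set $U\subset Y$ with morphisms $\iota:U\to\CC^m$ and $\rho:\CC^m\to Y$ such that $\rho\circ\iota$ is the inclusion. We call $Y$ \textbf{parametrizable} if it is covered by charts.
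\end{defi}

Every smooth complete rational variety is parametrizable, and so is every smooth complete stably rational or retract rational one. Further examples are varieties covered by affine spaces, complements of algebraic subsets of codimension at least two in $\CC^k$, and simply connected semisimple groups (Lemmas \ref{flows} and \ref{examples}). Our main theorem reads as follows.

\begin{theo}\label{main-theo}
Let $Y$ be a parametrizable variety, for instance a smooth complete rational variety, and let $d\ge0$. There is a morphism $P:\CC^N\to Y$ with the following property. A holomorphic map $f:X\to Y$ from a reduced Stein space of dimension at most $d$ is null-homotopic if and only if
\[
 f=P\circ\xi\qquad\text{for some holomorphic map }\xi:X\to\CC^N .
\]
\end{theo}

It is deduced from a statement about arbitrary homotopy classes. By a \textbf{spray} on $Y$ we mean a morphism $S:Y\times\CC^N\to Y$ with $S(y,0)=y$. It is \textbf{dominating} if each $S(y,\cdot)$ is a submersion at $0$.

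\begin{theo}\label{main-theo2}
Let $Y$ be a quasi-affine parametrizable variety and let $d\ge0$. There is a dominating spray $S:Y\times\CC^N\to Y$ with the following property. Two holomorphic maps $f_0,f_1:X\to Y$ from a reduced Stein space of dimension at most $d$ are homotopic if and only if
\[
 f_1=S(f_0,\xi)\qquad\text{for some holomorphic map }\xi:X\to\CC^N .
\]
\end{theo}

Thus homotopy and $s$-homotopy coincide for a suitable algebraic spray. We record three consequences. The first describes all entire solutions of the equations of a rational variety. It applies, for example, to $f_0^3+f_1^3+f_2^3+f_3^3=0$.

\begin{coro}\label{cor-entire}
Let $Y\subset\mathbb{P}^n$ be a smooth rational projective variety and let $d\ge1$. There are polynomials $P_0,\dots,P_n$ on some $\CC^N$, without common zeros and satisfying the homogeneous equations of $Y$, with the following property. Every solution $(f_0,\dots,f_n)$ of these equations in entire functions on $\CC^d$ without common zeros has the form
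\[
 f_\nu=e^{g}P_\nu(\xi_1,\dots,\xi_N),\qquad \nu=0,\dots,n,
\]
with entire functions $g,\xi_1,\dots,\xi_N$.
\end{coro}

The second says that topological homotopies can be replaced by algebraic ones.

\begin{coro}\label{cor-homotopy}
Let $Y$ be parametrizable and let $X$ be a finite dimensional reduced Stein space. Any two homotopic holomorphic maps $X\to Y$ are joined by a holomorphic map $F:X\times\CC\to Y$ for which all the curves $F(x,\cdot)$ belong to one algebraic family. If $Y$ is affine, then the set $Y(\mathcal O(X))$, modulo the homotopies given by $Y(\mathcal O(X)[t])$, is in natural bijection with the set $[X,Y]$ of continuous homotopy classes.
\end{coro}

The third returns to matrices. In rank at least two it contains Theorem \ref{old-theo} and the factorization theorem of \cite{HKT}.

\begin{coro}\label{cor-groups}
Let $G$ be a simply connected complex simple group of rank at least two and let $d\ge 0$. There is a number $K$ such that every null-homotopic holomorphic map from a reduced Stein space of dimension at most $d$ to $G$ is a product of $K$ holomorphic maps into root subgroups.
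\end{coro}

\subsection{Strategy of the proof}
As in \cite{IK,HKT}, we first solve the problem continuously and then apply an Oka principle. For matrix groups, the second step rests on complete vector fields tangent to the fibers of an explicit map. For a general morphism $P:\CC^N\to Y$ the fibers need not be Oka manifolds, and they vary in moduli. We remove both difficulties, over one chart at a time, by enlarging $P$.

\begin{defi}\label{def-enl}
Let $P:\CC^N\to Y$ be a morphism and let $U\subset Y$ be Zariski open. An \textbf{Oka enlargement of $P$ over $U$} consists of a smooth affine variety $O$ which is an Oka manifold, and of morphisms $i$, $P'$, $\kappa$ and $j:P^{-1}(U)\to O$ such that $P'\circ i=P$ and the following diagram commutes:
\[
\begin{tikzcd}[column sep=large]
P^{-1}(U) \arrow[r,"{(P,\,j)}"] \arrow[d,hook] & U\times O \arrow[r,"\mathrm{pr}"] \arrow[d,"\kappa"] & U \arrow[d,hook]\\
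\CC^N \arrow[r,"i"'] & \CC^{N'} \arrow[r,"P'"'] & Y.
\end{tikzcd}
\]
\end{defi}

We call a chart \textbf{principal} if $U$ is affine and $U=\{a\ne0\}$ for a regular function $a$ on $Y$. A quasi-affine parametrizable variety is covered by finitely many principal charts. The core of the paper is the following.

\begin{prop}\label{key}
Let $U$ be a principal chart of a smooth irreducible variety $Y$. Every dominant morphism $P:\CC^N\to Y$ has an Oka enlargement over $U$.
\end{prop}

We first treat complements of subsets of codimension two in affine space (Section \ref{sec-codim}). There $O$ is built from polynomial curves whose last coordinate has much larger degree than the others. The general case is reduced to this one in Section \ref{sec-norm}. The set $P^{-1}(U)$ is the complement of a hypersurface, which may be hyperbolic. We write its equation as the restriction of the norm form of a family of finite algebras. The locus where the norm does not vanish is a family of algebraic groups, and $P$ extends to the larger space away from codimension two.

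That the spaces we construct are Oka follows from the recent local criterion of An, Du, Guo, Wang and Xie \cite{ADGWX}, which builds on \cite{OAI}.

\section{The Oka principle and parametrizable varieties}

We use two results of Oka theory. The first is Forstneri\v c's Oka principle for maps that may degenerate over a subvariety. We state a special case of \cite[Theorem 2.1]{For1}; see also \cite[Section 6.14]{For2}. Its ellipticity hypothesis is satisfied because a Stein Oka manifold carries a dominating holomorphic spray \cite[Section 5.6]{For2}.

\begin{theo}\label{oka}
Let $X$ be a reduced Stein space, $X'\subset X$ a closed analytic subset, and $Z\to X$ a holomorphic map from a reduced complex space. Assume that over $X\setminus X'$ this map is a holomorphic fiber bundle whose fiber is a Stein Oka manifold. Let $\sigma$ be a continuous section that is holomorphic near $X'$. Then $\sigma$ is homotopic, through continuous sections, to a holomorphic section that agrees with $\sigma$ along $X'$ to any prescribed finite order.
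\end{theo}

The second is \cite[Theorem 1.9, Lemma 2.1 and Proposition 2.2]{ADGWX}.

\begin{theo}\label{local}
Let $O$ be a connected complex manifold of dimension $n$. Assume that each point $o$ outside a proper closed analytic subset satisfies one of the following conditions.
\begin{itemize}
\item[(i)] There are a neighborhood $V$ of $o$ and holomorphic maps $h_1,\dots,h_n:V\times\CC\to O$ with $h_\nu(v,0)=v$, such that the velocities of the curves $h_\nu(o,\cdot)$ at $0$ span $T_oO$.
\item[(ii)] There is a holomorphic map $\CC^n\to O$ that is locally biholomorphic at some preimage of $o$.
\end{itemize}
Then $O$ is an Oka manifold.
\end{theo}

On the algebraic side we repeatedly use Gromov's way of clearing denominators \cite[3.5.B]{Gro}. We write $V_a=\{a\neq0\}$ for a regular function $a$ on a variety $V$.

\begin{lemm}\label{clear}
Let $g:V\to Y$ and $H:V_a\times\CC^k\to Y$ be morphisms of varieties with $H(v,0)=g(v)$ on $V_a$. For all large $M$, the map $H(v,a(v)^M\zeta)$ extends to a morphism $V\times\CC^k\to Y$, equal to $g(v)$ where $a(v)=0$.
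\end{lemm}

\begin{proof}
Passing to a finite open cover of $V$, we may assume that $V$ is affine and that $g(V)$ lies in an affine open set $Y'\subset Y$. The complement of $H^{-1}(Y')$ misses $\{\zeta=0\}$, so some $q\in 1+(\zeta)\subset\CC[V_a][\zeta]$ vanishes on it. On $\{q\ne0\}$ the coordinates of $H$ have the form $g_\nu+p_\nu/q^l$ with $p_\nu\in(\zeta)$. After substituting $a^M\zeta$ for $\zeta$, with $M$ large, the polynomials $q-1$ and $p_\nu$ lie in $a\,\CC[V][\zeta]$. These formulas then define the extension near $\{a=0\}$.
\end{proof}

The automorphisms in the next lemma are those of Gromov \cite{Gro} and Winkelmann \cite{Win}.

\begin{lemm}\label{flows}
Let $W=\CC^k\setminus A$, where $A$ is algebraic of codimension at least two, and let $w_0\in W$. There is a polynomial family $\phi(v)$, $v\in\CC^k$, of automorphisms of $\CC^k$ preserving $W$, with polynomial inverse family, and there are a polynomial $a$ and a morphism $\iota:U=\{a\ne0\}\to\CC^k$ such that
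\[
 w_0\in U\subset W,\qquad \phi(\iota w)\,w_0=w\quad\text{for } w\in U .
\]
In particular, $U$ is a principal chart of $W$.
\end{lemm}

\begin{proof}
For a general vector $\epsilon$, the projection along $\epsilon$ maps $A$ onto a closed set that omits the image of $w_0$. Hence there are a basis $\epsilon_1,\dots,\epsilon_k$ and polynomials $p_\nu$, invariant under translation along $\epsilon_\nu$, with $p_\nu|_A=0$ and $p_\nu(w_0)\neq0$. Let $\phi(v)$ be the composition of the maps $w\mapsto w+v_\nu p_\nu(w)\epsilon_\nu$, applied in the order $\nu=1,\dots,k$. For $w=w_0+\sum c_\nu\epsilon_\nu$ put $w^{(\nu)}=w_0+\sum_{\mu<\nu}c_\mu\epsilon_\mu$. Take $a(w)=\prod_\nu p_\nu(w^{(\nu)})$ and $\iota(w)_\nu=c_\nu/p_\nu(w^{(\nu)})$.
\end{proof}

\begin{lemm}\label{examples}
\begin{itemize}
\item[(a)] Smooth complete retract rational varieties and simply connected semisimple groups are parametrizable.
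\item[(b)] A parametrizable variety is simply connected.
\item[(c)] If $Y$ is parametrizable, there is a torsor $\pi:\tilde Y\to Y$ under a vector bundle such that $\tilde Y$ is affine and parametrizable.
\end{itemize}
\end{lemm}

\begin{proof}
(a) Let $Y$ be smooth and retract rational, and let $y\in Y$. By Banecki's theorem \cite{Ban}, the inclusion of some Zariski neighborhood of $y$ factors through a Zariski open set $V\subset\CC^k$. If $Y$ is complete, the morphism $V\to Y$ extends to the complement $W$ of a subset of codimension at least two. Composing with a chart of $W$ from Lemma \ref{flows} gives a chart at $y$.

In a simply connected semisimple group, a maximal torus is the direct product of the images of the simple coroots. By the usual identity in $\mathrm{SL}_2$, an element of the big cell is therefore a product of a fixed sequence of root elements whose parameters are regular functions on the cell. So the big cell and its translates are charts.

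(b) For a chart $U$, the map $\pi_1(U)\to\pi_1(Y)$ is onto because $Y$ is smooth. It is trivial because it factors through $\pi_1(\CC^m)$.

(c) An affine torsor exists by the Jouanolou--Thomason lemma \cite[Proposition 4.4]{Wei}. For a chart $(U,\iota,\rho)$, the inclusion of $\pi^{-1}(U)$ factors through $\rho^*\tilde Y$. This is a torsor under a vector bundle on $\CC^m$, hence an affine space by Serre's vanishing theorem and the Quillen--Suslin theorem.
\end{proof}

\section{Proof of the main theorems}

We begin with the continuous problem. The use of the Calder--Siegel theorem follows Vaserstein \cite{Vas}, and the argument for uniformity follows \cite{IK}.

\begin{prop}\label{cont}
Let $Y$ be quasi-affine and parametrizable, and let $d\geq 0$. There is a dominating spray $S$ on $Y$ such that any two homotopic continuous maps $f_0,f_1:X\to Y$ from a metrizable space of covering dimension at most $d$ satisfy $f_1=S(f_0,\xi)$ for a continuous map $\xi$.
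\end{prop}

\begin{proof}
Cover $Y$ by principal charts $(U_\nu,\iota_\nu,\rho_\nu)$, where $U_\nu=\{a_\nu\ne0\}$ and $1\le\nu\le r$. By Lemma \ref{clear}, for large $M$ the formula
\[
 s_\nu(y,\zeta)=\rho_\nu\bigl(\iota_\nu y+a_\nu(y)^M\zeta\bigr)
\]
defines a spray on $Y$. It is dominating over $U_\nu$. Hence the composed spray $s(y,\zeta_1,\dots,\zeta_r)=s_r(\cdots s_1(y,\zeta_1)\cdots,\zeta_r)$ is dominating, and so is its $n$-fold iterate $s^{(n)}$.

Step 1: Call a homotopy $F:X\times[0,1]\to Y$ \emph{small} if each track $F(\{x\}\times[0,1])$ lies in some $U_\nu$. We claim that then $F(\cdot,1)=s(F(\cdot,0),\zeta)$ with $\zeta$ continuous. The points whose track lies in $U_\nu$ form an open set $X_\nu$. Take a partition of unity $\chi_\nu$ with supports in the sets $X_\nu$, and put $g_\nu=F(\cdot,\chi_1+\dots+\chi_\nu)$. Then $g_\nu=s_\nu(g_{\nu-1},\zeta_\nu)$, where
\[
 \zeta_\nu=\frac{\iota_\nu g_\nu-\iota_\nu g_{\nu-1}}{a_\nu(g_{\nu-1})^M}\quad\text{on }X_\nu,
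\]
and $\zeta_\nu=0$ outside the support of $\chi_\nu$. This proves the claim.

Step 2: There is a small deformation retraction of $Y$ onto a finite polyhedron. Triangulate a projective closure $\overline Y$ so that $\overline Y\setminus Y$ and all $\overline Y\setminus U_\nu$ are subcomplexes, and subdivide barycentrically. Let $K$ be the union of the closed simplices contained in $Y$. Retract $Y$ onto $K$ linearly in each simplex. The track of a point stays in its open simplex, except possibly for the endpoint, which lies in the closure of that simplex. If the endpoint belongs to $U_\nu$, then so does the whole track.

Step 3: By Step 2, the maps $f_0$ and $f_1$ are joined by small homotopies to two homotopic maps into $K$. The complex $K$ is finite, and it is simply connected by Lemma \ref{examples}. For such $K$ and a finite dimensional normal space $X$, the theorem of Calder and Siegel \cite{CS} says that the restriction $[\beta X,K]\to[X,K]$ is bijective. Here $\beta X$ is the Stone--\v Cech compactification. So our two maps are joined by a homotopy that extends to $\beta X\times[0,1]$. By compactness, a fine subdivision of $[0,1]$ cuts it into small homotopies. Step 1 now gives $f_1=s^{(n)}(f_0,\xi)$ for some $n$.

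If no $n$ worked for all $X,f_0,f_1$, we could choose a counterexample for each $n$. Their disjoint union would contradict what we have just proved.
\end{proof}

We pass to holomorphic solutions. The hypothesis is stated explicitly, because this step is also used within the proof of Proposition \ref{key}.

\begin{prop}\label{reduction}
Let $Y$ be a smooth irreducible quasi-affine variety. Assume that $Y$ is covered by principal charts over each of which every dominant morphism $\CC^N\to Y$ has an Oka enlargement. Then the conclusion of Theorem \ref{main-theo2} holds for $Y$.
\end{prop}

\begin{proof}
If $f_1=S(f_0,\xi)$, then $S(f_0,t\xi)$ is a homotopy. For the converse, fix a finite cover by charts as in the hypothesis.

Step 1: Enlarging a spray. Let $S:Y\times\CC^N\to Y$ be a spray. Let $U=\{a\ne0\}$ and $U'=\{a'\neq0\}$ be two of our charts, and let $\iota,\rho$ belong to $U$. The morphism $P(v,\xi)=S(\rho(v),\xi)$ is dominant. Choose an Oka enlargement $(O,i,P',\kappa,j)$ of $P$ over $U'$. By Lemma \ref{clear}, for large $M$ the formula
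\begin{equation}\label{Sprime}
 S'(y,\xi,\eta)=P'\bigl(i(\iota y,\xi)+a(y)^M\eta\bigr)
\end{equation}
defines a spray on $Y$ with $S'(y,\xi,0)=S(y,\xi)$.

Step 2: Let $f_0,f_1:\Omega\to Y$ be holomorphic maps on a reduced Stein space, and put $b=a(f_0)\,a'(f_1)$. Suppose that $\xi_0$ is a continuous solution of $f_1=S(f_0,\xi_0)$ which is holomorphic near $\{b=0\}$. We claim that $(\xi_0,0)$ is homotopic, through continuous solutions of $f_1=S'(f_0,\xi,\eta)$, to a holomorphic solution.

Embed $O$ as a closed subvariety of some $\CC^n$, and extend $\kappa$ to a morphism on $U'\times\CC^n$. The map $j(\iota y,\xi)$ is regular on the subset of $Y\times\CC^N$ where $a(y)\,a'(S(y,\xi))\neq0$. For large $l$, its product with the $l$-th power of this function extends to a morphism $\tilde j:Y\times\CC^N\to\CC^n$.

Let $Z\subset\Omega\times\CC^N\times\CC^n\times\CC^{N'}$ be the set of points $(x,\xi,u,\eta)$ that satisfy $f_1(x)=S'(f_0(x),\xi,\eta)$ and, in case $b(x)\ne0$, also
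\begin{equation}\label{Zeq}
 \frac{u}{b(x)^l}\in O,\qquad
 \eta=\frac{\kappa\bigl(f_1(x),u/b(x)^l\bigr)-i\bigl(\iota f_0(x),\xi\bigr)}{a(f_0(x))^M}.
\end{equation}
After multiplication by a high power of $b$, the equations \eqref{Zeq} become holomorphic everywhere and hold trivially where $b=0$. So $Z$ is a closed analytic set.

Where $b\ne0$, the conditions \eqref{Zeq} imply $f_1=S'(f_0,\xi,\eta)$, by \eqref{Sprime} and the identity $P'\circ\kappa=\mathrm{pr}$. Hence, over $\{b\ne0\}$, the projection $Z\to\Omega$ is a trivial bundle with the Stein Oka fiber $\CC^N\times O$. By the left square in Definition \ref{def-enl},
\[
 x\longmapsto\bigl(x,\ \xi_0(x),\ \tilde j(f_0(x),\xi_0(x)),\ 0\bigr)
\]
is a section of $Z$. It is continuous, and holomorphic near $\{b=0\}$. The claim follows from Theorem \ref{oka}.

Step 3: Induction. Number the ordered pairs of charts from $1$ to $r$. Let $S_r$ be the spray of Proposition \ref{cont} for covering dimension $2d$. Let $S_{\nu-1}$ be obtained from $S_\nu$ by Step 1, using the $\nu$-th pair. These sprays are dominating and depend only on $Y$ and $d$.

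Let $f_0,f_1:X\to Y$ be homotopic holomorphic maps, with $\dim X\le d$. The pairs of charts give functions $b_1,\dots,b_r\in\mathcal O(X)$ as in Step 2, and these have no common zero. Put $X_\nu=\{b_1=\dots=b_\nu=0\}$, so that $X_0=X$ and $X_r=\emptyset$. We show by descending induction that $f_1=S_\nu(f_0,\xi)$ has a continuous solution on $X$ which is holomorphic on an open neighborhood $\Omega_\nu$ of $X_\nu$. For $\nu=r$ this is Proposition \ref{cont}.

Let $\xi$ be such a solution for some $\nu\geq1$. The closed set $\{b_\nu=0\}\setminus\Omega_\nu$ is disjoint from $X_{\nu-1}$. By Siu's theorem \cite{Siu}, $X_{\nu-1}$ has a Stein open neighborhood $\Omega$ that avoids it. Step 2 gives a homotopy $\mu_t$ of solutions of $f_1=S_{\nu-1}(f_0,\mu_t)$ on $\Omega$, with $\mu_0=(\xi,0)$ and $\mu_1$ holomorphic. Choose a continuous function $\chi:X\to[0,1]$, supported in $\Omega$ and equal to $1$ near $X_{\nu-1}$. Then $\mu_{\chi(x)}(x)$, extended by $(\xi,0)$ outside $\Omega$, is the required solution for $\nu-1$.

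For $\nu=0$ the solution is holomorphic on $X$, so we may take $S=S_0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main-theo2} and \ref{main-theo}]
Theorem \ref{main-theo2} follows from Proposition \ref{reduction} and from Proposition \ref{key}, which is proved in the next two sections.

For Theorem \ref{main-theo}, take $\pi:\tilde Y\to Y$ as in Lemma \ref{examples}(c), a point $\tilde y\in\tilde Y$, and the spray $S$ of Theorem \ref{main-theo2} on $\tilde Y$. Put $P(\xi)=\pi(S(\tilde y,\xi))$. A holomorphic map $f:X\to Y$ has a holomorphic lift $\tilde f$ to $\tilde Y$ by Cartan's Theorem B. Since $\pi$ is a homotopy equivalence, $\tilde f$ is homotopic to the constant $\tilde y$ whenever $f$ is null-homotopic. Then $\tilde f=S(\tilde y,\xi)$ and $f=P\circ\xi$. The converse is clear.
\end{proof}

\section{Oka enlargements for complements of codimension two}\label{sec-codim}

In this section $W=\CC^k\setminus A$, where $k\ge2$ and the algebraic set $A$ is empty or of pure codimension two. We fix $w_0\in W$, and $\phi$, $a$, $U$, $\iota$ as in Lemma \ref{flows}. For a nonzero polynomial $p$ we write $p_{\rm top}$ for its homogeneous part of highest degree.

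\begin{lemm}\label{curves}
Let $e:\CC^n\to W$ be a morphism. There are a finite dimensional affine space $\mathcal C$ of polynomial curves $\gamma:\CC\to\CC^k$ with $\gamma(0)=e(0)$, a polynomial $R$ on $\mathcal C$, and a morphism $\hat e:\CC^n\to\mathcal C$ such that:
\begin{itemize}
\item[(a)] $\gamma(\CC)\subset W$ if and only if $R(\gamma)\ne0$;
\item[(b)] $R\circ\hat e=1$, and $\hat e(\xi)(1)=e(\xi)$ for all $\xi$;
\item[(c)] $\mathcal Q=\{\gamma\in\mathcal C: R(\gamma)\neq0,\ \gamma(1)=w_0\}$ is a nonempty connected Oka manifold.
\end{itemize}
\end{lemm}

\begin{proof}
Choose general linear coordinates $(x,y)\in\CC^{k-1}\times\CC$, and let $\pi(x,y)=x$. Then $\pi|_A$ is finite and birational onto a hypersurface $\{p=0\}$ that contains neither $\pi(e(0))$ nor $\pi(w_0)$. (If $A=\emptyset$, take $p=1$.) In particular, there is an algebraic set $B\subset\CC^{k-1}$ of codimension at least two, outside which the fibers of $\pi|_A$ have at most one point.

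Next choose a general vector $\epsilon$, so that $\pi\epsilon\ne0$ and $p_{\rm top}(\pi\epsilon)\ne0$. Choose also a polynomial $p_1$, invariant under translation along $\epsilon$, with $p_1|_A=0$ and $p_1(e(0))\neq0$.

Let $n_1\ge3$ be large, and let $n_2=n_1(\deg p+1)+2$. Define $\mathcal C$ as the space of curves $\gamma=(x(t),y(t))$ with $\gamma(0)=e(0)$ and
\[
 x(t)=t^{n_1}\pi\epsilon+\text{lower terms},\qquad y(t)=t^{n_2}+\text{lower terms}.
\]
The polynomial $p(x(t))$ has degree $n_1\deg p$ and the constant leading coefficient $p_{\rm top}(\pi\epsilon)$.

Step 1: Proof of (a). The set $\{(\gamma,t):\gamma(t)\in A\}$ is contained in $\{p(x(t))=0\}$, so it is finite over $\mathcal C$. It lies in $\{t\ne0\}$, where the evaluation map is a submersion, so it is empty or of pure codimension two in $\mathcal C\times\CC$. Its image in $\mathcal C$ is therefore the zero set of a polynomial $R$.

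Step 2: Proof of (b). The polynomial $q=p_1\circ e$ is not zero. Pick $\omega\in\CC^n$ with $q_{\rm top}(\omega)\ne0$, and put
\[
 \gamma_0(t)=e\bigl(t\xi+t(t-1)\omega\bigr).
\]
This curve lies in $W$ and runs from $e(0)$ to $e(\xi)$. The polynomial $p_1(\gamma_0(t))$ has degree $2\deg q$ and leading coefficient $q_{\rm top}(\omega)$, independently of $\xi$. Set
\[
 \gamma_1=\gamma_0+\frac{t^{\nu_1}(t-1)\,p_1(\gamma_0)}{q_{\rm top}(\omega)}\,\epsilon,\qquad
 \gamma_2=\gamma_1+\frac{t^{\nu_2}(t-1)\,p(\pi\gamma_1)}{p_{\rm top}(\pi\epsilon)}\,(0,1),
\]
where $\nu_1=n_1-1-2\deg q$ and $\nu_2=n_1+1$. We take $n_1$ so large that $\nu_1\geq 1$ and $n_1>2\deg e$. Then $\gamma_2\in\mathcal C$ and $\gamma_2(1)=e(\xi)$.

For each $t$, both modifications apply an automorphism of $\CC^k$ that fixes $A$ pointwise. So $\gamma_2$ lies in $W$. Put $\hat e(\xi)=\gamma_2$. The polynomial $R\circ\hat e$ has no zeros and is therefore constant. We rescale $R$ to make it $1$.

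Step 3: The structure of $\mathcal Q$. The curves in $\mathcal C$ with $\gamma(1)=w_0$ form a product $\mathcal B\times\mathcal F$ of affine spaces, corresponding to $x(\cdot)$ and $y(\cdot)$. Here $\dim\mathcal F=n_2-2\geq n_1\deg p$.

For $x\in\mathcal B$ there are finitely many pairs $(t_\nu,y_\nu)$ with $(x(t_\nu),y_\nu)\in A$, and $t_\nu\ne0,1$ for each of them. The fiber of $\mathcal Q\to\mathcal B$ over $x$ is the complement in $\mathcal F$ of the hyperplanes $y(t_\nu)=y_\nu$. In particular every fiber is nonempty. Being Zariski open in an affine space, $\mathcal Q$ is connected.

For $t\neq0,1$ the evaluation $\mathcal B\to\CC^{k-1}$ at $t$ is a surjective affine map, so a general curve $x\in\mathcal B$ misses $B$. The variety of triples $(x,t_\nu,y_\nu)$ is finite over $\mathcal B$. Hence there is a nonzero polynomial $\delta$ on $\mathcal B$ such that, over $\{\delta\ne0\}$, this variety is an unramified covering and the numbers $t_\nu$ are distinct. The number $r$ of sheets is at most $n_1\deg p$. By Lagrange interpolation, the functions $y(t_\nu)-y_\nu$ are part of a system of affine coordinates on $\mathcal F$, which locally depends holomorphically on $x$. So, over $\{\delta\neq0\}$, the map $\mathcal Q\to\mathcal B$ is a holomorphic fiber bundle with fiber
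\[
 (\CC^*)^r\times\CC^{\,n_2-2-r}.
\]

Step 4: Proof of (c). We verify condition (i) of Theorem \ref{local} at every $\gamma_*\in\mathcal Q$ whose component $x_*$ satisfies $\delta(x_*)\neq0$. A local trivialization of the bundle gives families of entire curves in all vertical directions. The vectors $v$ tangent to $\mathcal B$ with $\delta_{\rm top}(v)\ne0$ span the tangent space. So it suffices to find, for each such $v$, a family whose velocity projects to $v$.

Let $V\subset\mathcal Q$ be a small ball around $\gamma_*$, and write $\gamma=(x_\gamma,y_\gamma)$. Pull $\mathcal Q\to\mathcal B$ back by
\[
 V\times\CC\to\mathcal B,\qquad(\gamma,\lambda)\mapsto x_\gamma+\lambda v .
\]
The degree of $\lambda\mapsto\delta(x_\gamma+\lambda v)$ does not depend on $\gamma$. Choose disjoint closed discs $\Delta_0$ around $0$ and $\Delta_1,\dots,\Delta_l$ around the roots for $\gamma=\gamma_*$. After shrinking $V$, the roots for all $\gamma\in V$ lie in the interiors of $\Delta_1,\dots,\Delta_l$.

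If the discs and $V$ are small, then $y=y_\gamma$ is a section over $V\times\Delta_0$. Since all fibers are nonempty, a suitable constant $y$ is a section over $V\times\Delta_\nu$ for each $\nu\ge1$. Outside the open discs we have a fiber bundle with connected fiber. The plane minus the open discs deformation retracts onto a graph containing the boundary circles, and $V$ is contractible. So these sections extend to a continuous section over $V\times\CC$.

Apply Theorem \ref{oka} with $X'=\{\lambda\,\delta(x_\gamma+\lambda v)=0\}$. We obtain a holomorphic map $h:V\times\CC\to\mathcal Q$ that lies over $x_\gamma+\lambda v$ and satisfies $h(\gamma,0)=\gamma$. This is the family we need.
\end{proof}

We now construct Oka enlargements for $W$, in a stronger form that is needed later.

\begin{prop}\label{codim}
Every dominant morphism $P:\CC^N\to W$ factors as
\[
 \CC^N\xrightarrow{\ \alpha\ }D\xrightarrow{\ \beta\ }\CC^{N'}\xrightarrow{\ P'\ }W,
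\]
where $D$ is a smooth irreducible affine variety with the following property. For $q=P'\circ\beta$, the variety $q^{-1}(U)$ is isomorphic over $U$ to $U\times O_0$, with $O_0$ a connected affine Oka manifold.
\end{prop}

\begin{proof}
Apply Lemma \ref{curves} to $e(\xi,v)=\phi(v)^{-1}P(\xi)$. Let $\mathcal C_0$ be the vector space of translations of $\mathcal C$. By Lemma \ref{clear} we may replace $R$ by a power so that
\[
 G(\gamma,t)=\gamma\bigl(R(\gamma)\,t\bigr)
\]
is a morphism $\mathcal C\times\CC\to W$. For $\xi\in\CC^N$, $w\in U$, $\zeta\in\mathcal C_0$ and $\tau\in\CC$, put
\[
 P'(\xi,w,\zeta,\tau)=\phi(\iota w)\,G\bigl(\hat e(\xi,\iota w)+a(w)^M\zeta,\ 1+a(w)^M\tau\bigr).
\]
For $\zeta=0$ and $\tau=0$ this equals $P(\xi)$, by Lemma \ref{curves}(b). So for large $M$, Lemma \ref{clear} extends $P'$ to a morphism from the affine space $\CC^N\times\CC^k\times\mathcal C_0\times\CC$ to $W$.

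Let $M'$ be large, and write
\[
 \gamma=\hat e(\xi,\iota w)+a(w)^{M+M'}\zeta .
\]
The denominators of $\iota$ are powers of $a$. Hence
\begin{align*}
 \phi(\iota w)\bigl(w_0-a(w)^{M+M'}\zeta(1)\bigr)&=w+a(w)^2E(w,\zeta),\\
 R(\gamma)&=1+a(w)^ME'(\xi,w,\zeta),
\end{align*}
where $E$ and $E'$ are polynomial and vanish for $\zeta=0$. Define the affine variety
\[
 D=\bigl\{(\xi,w,\zeta)\in\CC^N\times\CC^k\times\mathcal C_0:\ P(\xi)=w+a(w)^2E,\quad 1+a(w)^ME'\neq0\bigr\}.
\]

Where $a(w)\ne0$, the two conditions say that $\gamma(1)=w_0$ and $R(\gamma)\ne0$. So $(w,\gamma,\xi)$ identifies this part of $D$ with $U\times O_0$, where $O_0=\mathcal Q\times\CC^N$.

At a point of $D$ with $a(w)=0$, the derivative of $w+a^2E$ with respect to $w$ is the identity. There $D$ is smooth, with local coordinates $(\xi,\zeta)$. The subset $\{a(w)=0\}$ of $D$ is contained in $\{a(P(\xi))=0\}$, so it is nowhere dense, because $P$ is dominant. Thus $D$ is smooth and irreducible.

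Finally put
\[
 \alpha(\xi)=(\xi,P(\xi),0),\qquad
 \beta(\xi,w,\zeta)=\Bigl(\xi,\ w,\ a(w)^{M'}\zeta,\ \frac{-E'}{1+a(w)^ME'}\Bigr).
\]
Where $a(w)\ne0$ we find
\[
 P'(\beta(\xi,w,\zeta))=\phi(\iota w)\,G\bigl(\gamma,1/R(\gamma)\bigr)=\phi(\iota w)\,w_0=w .
\]
By density $q(\xi,w,\zeta)=w$ on all of $D$, and hence $q\circ\alpha=P$.
\end{proof}

\begin{coro}\label{W-theo}
The conclusion of Theorem \ref{main-theo2} holds for $W$.
\end{coro}

\begin{proof}
In Proposition \ref{codim}, let $i=\beta\circ\alpha$, let $\kappa$ be the restriction of $\beta$ to $q^{-1}(U)=U\times O_0$, and let $j$ be the $O_0$-component of $\alpha$. This is an Oka enlargement of $P$ over $U$. As $w_0$ varies, the charts $U$ cover $W$. Apply Proposition \ref{reduction}.
\end{proof}

\section{Norm forms and the general case}\label{sec-norm}

We prove Proposition \ref{key}. Let $U=\{a\ne0\}$ be a principal chart of $Y$, with $\iota:U\to\CC^m$ and $\rho:\CC^m\to Y$. Let $P:\CC^N\to Y$ be dominant, so that the polynomial $h=a\circ P$ is not zero.

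If $h$ is constant, take $O$ to be a point, $P'=\rho$, $i=\iota\circ P$ and $\kappa=\iota$. Otherwise, replace $a$ by a constant multiple of $a^2$ and change coordinates linearly. We may then write $\xi=(z,\theta)\in\CC^{N-1}\times\CC$, with $h$ monic in $\theta$ of degree $n\ge2$.

For each $z$ let $L_z=\CC[\vartheta]/(h(z,\vartheta))$. This algebra has the basis $1,\vartheta,\dots,\vartheta^{n-1}$. Put
\[
 \LL=\{(z,u):u\in L_z\}\cong\CC^{N-1+n},\qquad \TT=\{\Nm\ne0\}\subset\LL,
\]
where $\Nm(z,u)$ is the determinant of multiplication by $u$ on $L_z$. The embedding
\[
 \ell:\CC^N\to\LL,\qquad\ell(z,\theta)=(z,\theta-\vartheta),
\]
satisfies $\Nm\circ\,\ell=h$.

\begin{lemm}\label{retraction}
There are a polynomial $c$ on $\LL$ and a morphism $r:V=\{c\ne0\}\to\CC^N$ such that:
\begin{itemize}
\item[(a)] $\ell(\CC^N)\subset V$ and $r\circ\ell=\mathrm{id}$;
\item[(b)] $h\circ r$ has no zeros on $V\cap\TT$;
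\item[(c)] $A=\{c=\Nm=0\}$ is empty or of pure codimension two in $\LL$.
\end{itemize}
\end{lemm}

\begin{proof}
Let $J(z,u)$ be the determinant of $1,u,\dots,u^{n-1}$ in the basis of $L_z$. On $\{J\ne0\}$ we have
\[
 \vartheta=c_0+c_1u+\dots+c_{n-1}u^{n-1}
\]
with unique regular functions $c_\nu$. Put $r(z,u)=(z,c_0)$ and $u'=-(c_1+c_2u+\dots+c_{n-1}u^{n-2})$. Then $c_0-\vartheta=uu'$, and so
\[
 h(r(z,u))=\Nm(z,u)\,\Nm(z,u').
\]
Let $c=J^l\Nm(z,u')$, with $l$ so large that $c$ is a polynomial divisible by $J$. This gives (b). For $u=\theta-\vartheta$ we have $J=\pm1$, $c_0=\theta$ and $u'=1$. This gives (a).

If $\Nm(z,u)=0$, then $u$, viewed as a polynomial in $\vartheta$, vanishes at some root $\theta$ of $h(z,\cdot)$. The elements of $L_z$ that vanish at $\theta$ form a linear space. It is contained in $\{\Nm=0\}$ and contains the point $\ell(z,\theta)$ of $V$. Hence $V$ meets $\{\Nm=0\}$ in a dense subset, which gives (c).
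\end{proof}

Put $W=\LL\setminus A=V\cup\TT$. The results of Section \ref{sec-codim} apply to $W$. In the next lemma we deduce dominability of a fibration from the existence of one global section, an idea that goes back to Buzzard and Lu \cite{BL}.

\begin{lemm}\label{O}
The morphism $\ell:\CC^N\to W$ factors as
\[
 \CC^N\xrightarrow{\ \hat\ell\ }D\xrightarrow{\ \beta\ }\CC^{N_1}\xrightarrow{\ Q\ }W,
\]
where $D$ is a smooth affine variety such that, for $q=Q\circ\beta$, the affine variety $O=q^{-1}(\TT)$ is an Oka manifold.
\end{lemm}

\begin{proof}
Consider the holomorphic map
\[
 \exp:\LL\to\TT,\qquad (z,u)\mapsto(z,e^u),
\]
the exponential being taken in $L_z$. It is locally biholomorphic. It is onto, because every unit of a finite dimensional commutative $\CC$-algebra has a logarithm.

As a map into $W$, it is homotopic to the constant $\ell(0)$. By Corollary \ref{W-theo} there are a dominating spray $S$ on $W$ and a holomorphic map $\psi$ on $\LL$ with $\exp=S(\ell(0),\psi)$. Apply Proposition \ref{codim}, at any point of $W$, to the dominant morphism $(\xi,\eta)\mapsto S(\ell(\xi),\eta)$. We obtain $\alpha$, $D$, $\beta$, $Q$, and a dense Zariski open set $U_0\subset W$ with $q^{-1}(U_0)\cong U_0\times O_0$. Put
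\[
 \hat\ell(\xi)=\alpha(\xi,0),\qquad \sigma=\alpha(0,\psi).
\]
Then $q\circ\hat\ell=\ell$, and $\sigma:\LL\to O$ is a holomorphic map with $q\circ\sigma=\exp$.

The variety $O$ is a principal open subset of $D$, so it is smooth, irreducible and affine. By Theorem \ref{local}, it suffices to verify condition (ii) at every point $(w,o)\in(U_0\cap\TT)\times O_0$. Choose $\lambda_0\in\LL$ with $\exp\lambda_0=w$. Let
\[
 X=\LL\times\CC^{\dim O_0},\qquad
 X'=\{(\lambda,\omega):\exp\lambda\notin U_0\}\cup\{(\lambda_0,0)\},
\]
and let $Z\to X$ be the pull-back of $q:O\to\TT$ by $(\lambda,\omega)\mapsto\exp\lambda$.

Where $\exp\lambda\in U_0$, the space $Z$ is a trivial bundle with fiber $O_0$. The map $\sigma$ gives a holomorphic section over all of $X$. Since $O_0$ is connected, we can modify this section continuously inside a small ball around $(\lambda_0,0)$ so that, near the center, its $O_0$-component is a local parametrization $\omega\mapsto o(\omega)$ of $O_0$ with $o(0)=o$. Theorem \ref{oka} gives a holomorphic section with the same first jet at $(\lambda_0,0)$. The corresponding map $X\to O$ sends $(\lambda_0,0)$ to $(w,o)$ and is locally biholomorphic there.
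\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
By Lemma \ref{retraction}(b), the morphism $P\circ r:V\to Y$ sends $V\cap\TT$ into $U$. By Lemma \ref{clear}, for large $M$ the map
\[
 (w,\zeta)\longmapsto\rho\bigl(\iota P(r(w))+\Nm(w)^M\zeta\bigr)
\]
extends to a morphism $g_V:V\times\CC^m\to Y$ with $g_V(w,0)=P(r(w))$.

Glue $V\times\CC^m$, with fiber coordinate $\zeta$, to $\TT\times\CC^m$, with fiber coordinate $v$, by
\begin{equation}\label{glue}
 v=\iota P(r(w))+\Nm(w)^M\zeta\qquad\text{for }w\in V\cap\TT .
\end{equation}
Using $v/\Nm^M$ as the coordinate over $\TT$, we see that the result is a principal $\CC^m$-bundle $W^\sharp\to W$. The morphisms $g_V$ and $(w,v)\mapsto\rho(v)$ agree under \eqref{glue}. They define a morphism $g:W^\sharp\to Y$.

Take $\hat\ell,\beta,Q,q,O$ from Lemma \ref{O}. The pull-back
\[
 E=\CC^{N_1}\times_WW^\sharp
\]
is a principal $\CC^m$-bundle over an affine space, and is therefore isomorphic to $\CC^{N_1+m}$. Let $P':E\to Y$ be the projection to $W^\sharp$ followed by $g$. Define
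\begin{align*}
 i(\xi)&=\bigl(\beta\hat\ell(\xi),\ (\ell(\xi),\,\zeta=0)\bigr) &&\text{for }\xi\in\CC^N,\\
 \kappa(y,o)&=\bigl(\beta(o),\ (q(o),\,v=\iota y)\bigr) &&\text{for }(y,o)\in U\times O,\\
 j(\xi)&=\hat\ell(\xi) &&\text{for }\xi\in P^{-1}(U).
\end{align*}
The map $j$ takes values in $O$ because $\Nm\circ\,\ell=h$. We have $P'(i(\xi))=P(r(\ell(\xi)))=P(\xi)$ and $P'(\kappa(y,o))=\rho(\iota y)=y$.

Finally, let $\xi\in P^{-1}(U)$. Over $w=\ell(\xi)$, formula \eqref{glue} identifies $\zeta=0$ with $v=\iota P(\xi)$. Hence $\kappa(P(\xi),j(\xi))=i(\xi)$, and we have an Oka enlargement of $P$ over $U$.
\end{proof}

\section{Entire solutions, algebraic homotopies and matrices}

\begin{proof}[Proof of Corollary \ref{cor-entire}]
The morphism $P:\CC^N\to Y\subset\mathbb P^n$ of Theorem \ref{main-theo} is given by polynomials $P_0,\dots,P_n$ without common zeros. A solution $(f_0,\dots,f_n)$ defines a holomorphic map $\CC^d\to Y$. This map is null-homotopic, so it equals $P\circ\xi$. The tuples $(f_\nu)$ and $(P_\nu(\xi))$ then differ by an entire function without zeros.
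\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-homotopy}]
Take $\pi:\tilde Y\to Y$ and $S$ as in the proof of Theorem \ref{main-theo}. Homotopic holomorphic maps $f_0,f_1$ have homotopic holomorphic lifts $\tilde f_0,\tilde f_1$. So $\tilde f_1=S(\tilde f_0,\xi)$, and we put
\[
 F(x,t)=\pi\bigl(S(\tilde f_0(x),t\,\xi(x))\bigr).
\]
If $Y$ is affine, then $F\in Y(\mathcal O(X)[t])$, and this proves that the natural map to $[X,Y]$ is injective. It is surjective by Theorem \ref{oka}, since $Y$ has a dominating spray and is therefore Oka.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-groups}]
The morphism $P$ of Theorem \ref{main-theo} is an element of $G(\CC[\xi_1,\dots,\xi_N])$. In rank at least two this group is generated by root elements. This goes back to Suslin, Kopeiko and Abe; see \cite{Sta} for the general statement. Write $P$ as a product of $K$ root elements and substitute $\xi=\xi(x)$.
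\end{proof}

\begin{rema}
(a) Theorem \ref{main-theo} has no purely algebraic analogue, even for $d=1$. Suppose that every polynomial curve in $\mathrm{SL}_3(\CC)$ lifted to a polynomial curve along one morphism $P$. By the last proof, $\mathrm{SL}_3(\CC[x])$ would have bounded word length in the elementary matrices, contrary to van der Kallen's theorem \cite{vdK}.

(b) The proof gives no explicit value of $N$, and the spray in Theorem \ref{main-theo2} depends on $d$. We do not know whether the iterates of one spray suffice for all $d$, nor whether Theorem \ref{main-theo} holds for every algebraically elliptic variety.
\end{rema}

\begin{thebibliography}{ADGWX26}

\bibitem[ADGWX26]{ADGWX} S. An, Y.-H. Du, B. Guo, P.-C. Wang, S.-Y. Xie, \textit{Local characterizations of Oka manifolds} (version of October 14, 2026, titled \textit{A local approximation characterization of Oka manifolds}), preprint, arXiv:2610.10475.

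\bibitem[Ban24]{Ban} J. Banecki, \textit{Retract rational varieties are uniformly retract rational}, arXiv:2411.17892.

\bibitem[BL00]{BL} G. Buzzard, S. Lu, \textit{Algebraic surfaces holomorphically dominable by $\CC^2$}, Invent. Math. \textbf{139} (2000), 617--659.

\bibitem[CS78]{CS} A. Calder, J. Siegel, \textit{Homotopy and uniform homotopy}, Trans. Amer. Math. Soc. \textbf{235} (1978), 245--270; Part II, Proc. Amer. Math. Soc. \textbf{78} (1980), 288--290.

\bibitem[For03]{For1} F. Forstneri\v c, \textit{The Oka principle for multivalued sections of ramified mappings}, Forum Math. \textbf{15} (2003), 309--328.

\bibitem[For17]{For2} F. Forstneri\v c, \textit{Stein manifolds and holomorphic mappings}, second edition, Springer, Cham, 2017.

\bibitem[Gro89]{Gro} M. Gromov, \textit{Oka's principle for holomorphic sections of elliptic bundles}, J. Amer. Math. Soc. \textbf{2} (1989), 851--897.

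\bibitem[HKT25]{HKT} G. Huang, F. Kutzschebauch, P. Q. B. Tran, \textit{Unitriangular factorization of holomorphic symplectic matrices}, arXiv preprint, July 2025.

\bibitem[HT26]{HT} G. Huang, P. Q. B. Tran, \textit{Elementary factorization for continuous orthogonal matrices}, arXiv:2611.27838.

\bibitem[IoK23]{IoK} G. Ionita, F. Kutzschebauch, \textit{Holomorphic factorization of vector bundle automorphisms}, arXiv:2305.04350.

\bibitem[IK12]{IK} B. Ivarsson, F. Kutzschebauch, \textit{Holomorphic factorization of mappings into $\mathrm{SL}_n(\CC)$}, Ann. of Math. \textbf{175} (2012), 45--69.

\bibitem[IKL23]{IKL} B. Ivarsson, F. Kutzschebauch, E. L\o w, \textit{Holomorphic factorization of mappings into $\mathrm{Sp}_4(\CC)$}, Anal. PDE \textbf{16} (2023), 233--277.

\bibitem[Kus22]{Kus} Y. Kusakabe, \textit{Surjective morphisms onto subelliptic varieties}, arXiv preprint, 2022.

\bibitem[Kut19]{Kut} F. Kutzschebauch, \textit{Manifolds with infinite dimensional group of holomorphic automorphisms and the Linearization Problem}, arXiv:1903.00970.

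\bibitem[OAI26]{OAI} OpenAI, \textit{Every complex K3 surface is Oka}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[Sch25]{Scho} J. Schott, \textit{Holomorphic factorization of mappings into the symplectic group}, J. Eur. Math. Soc. (2025); arXiv:2207.05389.

\bibitem[Siu76]{Siu} Y.-T. Siu, \textit{Every Stein subvariety admits a Stein neighborhood}, Invent. Math. \textbf{38} (1976), 89--100.

\bibitem[Sta14]{Sta} A. Stavrova, \textit{Homotopy invariance of non-stable $K_1$-functors}, J. K-Theory \textbf{13} (2014), 199--248.

\bibitem[vdK82]{vdK} W. van der Kallen, \textit{$\mathrm{SL}_3(\CC[X])$ does not have bounded word length}, Lecture Notes in Math. \textbf{966}, Springer, 1982, 357--361.

\bibitem[Vas88]{Vas} L. N. Vaserstein, \textit{Reduction of a matrix depending on parameters to a diagonal form by addition operations}, Proc. Amer. Math. Soc. \textbf{103} (1988), 741--746.

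\bibitem[Wei89]{Wei} C. Weibel, \textit{Homotopy algebraic $K$-theory}, Contemp. Math. \textbf{83} (1989), 461--488.

\bibitem[Win90]{Win} J. Winkelmann, \textit{On automorphisms of complements of analytic subsets in $\CC^n$}, Math. Z. \textbf{204} (1990), 117--127.

\end{thebibliography}
\end{document}
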